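\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}

\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\NN{{\mathbb N}}
\def\FF{{\mathbb F}}

\title[Irreducible lattices in products]{Finite generation and distortion of irreducible lattices in products of locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every irreducible lattice in a product of two or more compactly generated locally compact groups is finitely generated. It is moreover quasi-isometrically embedded, exponentially integrable, and weakly cocompact. Thus the extra hypotheses placed on noncocompact lattices in the rigidity theorems of Shalom, Monod, and Bader-Shalom always hold.

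If there are $n$ factors and the lattice projects densely to every proper subproduct, then we also extend the filling theorem of Bestvina-Eskin-Wortman to this setting in dimensions below $n$, and we deduce finiteness properties.

The place of reduction theory is taken by a recurrence theorem for the random walk in a single factor.
\end{abstract}

\maketitle

The principal result of this paper is Theorem~\ref{t:main}. We begin with the question that it answers.

\subsection{Irreducible lattices}
All locally compact groups in this paper are second countable. Let $n\geq 2$, let $G_1,\ldots,G_n$ be compactly generated locally compact groups, and let
$$G=G_1\times\cdots\times G_n.$$
We write $|g|$ for the word length of $g\in G$ with respect to a relatively compact generating neighborhood of the identity, and we give $G$ the associated left-invariant metric.

A subgroup of $G$ is \emph{irreducible} if its projection to each $G_i$ is dense. It is \emph{strongly irreducible} if its projection to each $\prod_{j\neq i}G_j$ is dense. The two notions agree when $n=2$.

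\subsection{Substitutes for cocompactness}
A lattice $\Gamma\leq G$ is \emph{undistorted} if it is finitely generated and its word length $\|\cdot\|$ satisfies $\|\gamma\|\leq C|\gamma|$ for some $C$. The inclusion of $\Gamma$ in $G$ is then a quasi-isometric embedding.

Let $\mathcal D\subseteq G$ be a Borel fundamental domain for the left action of $\Gamma$. For $x\in\mathcal D$ and $g\in G$, define $\alpha(x,g)\in\Gamma$ by $xg\in\alpha(x,g)\mathcal D$. A finitely generated lattice is \emph{$p$-integrable} if $\mathcal D$ can be chosen so that $x\mapsto\|\alpha(x,g)\|$ is in $L^p(\mathcal D)$ for every $g$.

Finally, $\Gamma$ is \emph{weakly cocompact} if the representation of $G$ on the space $L^2_0(\Gamma\backslash G)$ of functions of mean zero does not have almost invariant vectors.

Cocompact lattices have all of these properties. In contrast, a noncocompact lattice in the automorphism group of a regular tree is never finitely generated \cite{BaL}, and Bekka-Lubotzky showed that it need not be weakly cocompact \cite{BeL}. The same is therefore true of a product of two such lattices, which is not irreducible.

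\subsection{Algebraic groups and Kac-Moody groups}
For products of algebraic groups, Lubotzky-Mozes-Raghunathan \cite{LMR} used arithmeticity to prove

\begin{theorem}\label{t:lmr}
If each $G_i$ is the group of points of an isotropic almost simple algebraic group over a local field, then every irreducible lattice in $G$ is undistorted.
\end{theorem}

Their theorem also covers a single simple factor of higher rank, about which we have nothing to add. Shalom deduced from it that these lattices are $2$-integrable \cite{Sh}. For Kac-Moody lattices, R\'emy proved integrability \cite{Re}, and Caprace-R\'emy proved that they are undistorted \cite{CR}.

Each of these proofs starts from an explicit description of $\Gamma\backslash G$, given by reduction theory or by a twin building. For arbitrary factors there is no such description. A lattice is finitely generated if it is cocompact or if $G$ has property (T), but to our knowledge the following has remained open in general.

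\begin{question}\label{q}
Is every irreducible lattice in $G$ finitely generated? If so, is it $2$-integrable and weakly cocompact?
\end{question}

These properties appear as hypotheses in the rigidity theory of lattices in products \cite{Sh,BS,Mo,GKM}. For finite generation, see also the problem list of Caprace-Monod \cite{CM}.

\subsection{Main result}
We answer Question~\ref{q} and extend Theorem~\ref{t:lmr} to arbitrary factors.

\begin{theorem}\label{t:main}
Let $\Gamma$ be an irreducible lattice in a product $G$ of $n\geq 2$ compactly generated locally compact groups. Then
\begin{quote}
$(i)$ $\Gamma$ is finitely generated and undistorted;
\medskip

\noindent $(ii)$ there is a fundamental domain $\mathcal D$ and some $c>0$ such that $\int_{\mathcal D}e^{c\|\alpha(x,g)\|}\,dx<\infty$ for every $g\in G$, so that $\Gamma$ is $p$-integrable for every $p<\infty$; and
\medskip

\noindent $(iii)$ $\Gamma$ is weakly cocompact.
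\end{quote}
\end{theorem}

\subsection{Rigidity}
Monod proved part $(i)$ of the next statement for irreducible lattices that are finitely generated, $2$-integrable, and weakly cocompact \cite{Mo}. Bader-Shalom proved part $(ii)$ for those that are finitely generated and $2$-integrable \cite{BS}. Theorem~\ref{t:main} supplies these hypotheses, so we have

\begin{corollary}\label{c:rigid}
Let $\Gamma\leq G$ be any irreducible lattice, and assume that the $G_i$ are noncompact.
\begin{quote}
$(i)$ Suppose $\Gamma$ acts by isometries on a complete \emph{CAT(0)} space, and that there is no unbounded subset on which every element of $\Gamma$ has bounded displacement. Then on some nonempty closed $\Gamma$-invariant subspace, the action extends to a continuous isometric action of $G$.
\medskip

\noindent $(ii)$ If $n=2$ and both factors are nondiscrete and topologically simple, then every nontrivial normal subgroup of $\Gamma$ has finite index.
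\end{quote}
\end{corollary}

\subsection{Commensurators}
Theorem~\ref{t:main} also has a consequence in which no product is visible. It applies, for example, to tree lattices $\Lambda$ that are not themselves finitely generated.

\begin{corollary}\label{c:comm}
Let $\Lambda$ be a lattice in a compactly generated locally compact group $L$. Let $\Gamma\leq L$ be generated by $\Lambda$ and finitely many elements that commensurate $\Lambda$. If $\Gamma$ is dense in $L$, then $\Gamma$ is finitely generated.
\end{corollary}

To see this, let $G_1$ be the closure of the image of $\Gamma$ in the group of permutations of $\Gamma/\Lambda$. The stabilizer $U\leq G_1$ of the trivial coset is open, and it is the closure of the image of $\Lambda$. It is compact because the orbits of $\Lambda$ are finite. Hence $G_1$ is locally compact and compactly generated. Under the diagonal embedding, $\Gamma\cap(U\times L)=\Lambda$ and $\Gamma\cdot(U\times L)=G_1\times L$. So $\Gamma$ is an irreducible lattice in $G_1\times L$, and Theorem~\ref{t:main} applies.

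\subsection{Coarse manifolds}
Being undistorted is a statement about paths. For its analogue in higher dimensions we use the language of Bestvina-Eskin-Wortman \cite{BEW}.

A \emph{coarse $k$-manifold} $\Sigma$ in a metric space is a map to that space from the vertex set of a compact triangulated $k$-manifold $M$. Its \emph{topological type} is the homeomorphism type of $M$, its \emph{volume} is the number of vertices, and its \emph{boundary} $\partial\Sigma$ is its restriction to $\partial M$. A map defined on the vertices of a simplicial complex has \emph{scale} $r$ if the images of adjacent vertices are at distance at most $r$.

\begin{theorem}\label{t:fill}
Let $\Gamma\leq G$ be a strongly irreducible lattice. For every $r_1$ there are $r_2$ and a polynomial $F$ with the following property. Let $k<n$, and let $\Sigma$ be a coarse $k$-manifold in $G$ of scale $r_1$ whose boundary lies in $\Gamma$. Then $\partial\Sigma$ is also the boundary of a coarse $k$-manifold in $\Gamma$ that has scale $r_2$, the topological type of $\Sigma$, and volume at most $F(\mathrm{vol}(\Sigma))$.

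For $k=1$ the bound on the volume is linear.
\end{theorem}

For $S$-arithmetic groups with $|S|=n$, this is the main theorem of \cite{BEW}. For lattices in real semisimple Lie groups, Leuzinger-Young have since obtained sharp filling inequalities in all dimensions up to the rank \cite{LY}. What is new in Theorem~\ref{t:fill} is that the factors are arbitrary.

\subsection{Finiteness properties}
Call $G$ \emph{coarsely $k$-connected} if for every $r$ there is an $r'$ such that each coarse sphere in $G$ of scale $r$ and dimension at most $k$ bounds a coarse ball of scale $r'$. Compactly presented groups are coarsely $1$-connected \cite[Chapter 8]{CH}.

Suppose that $G$ is coarsely $k$-connected with $k\leq n-2$, and that $\Gamma$ is as in Theorem~\ref{t:fill}. Then for every $r$ there is an $r''$ such that spheres of dimension at most $k$ in the Rips complex of $\Gamma$ at scale $r$ are null-homotopic at scale $r''$. Brown's criterion \cite{Br} says that a group with this property is of type $F_{k+1}$. This proves

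\begin{corollary}\label{c:fin}
If $G$ is coarsely $k$-connected and $k\leq n-2$, then every strongly irreducible lattice in $G$ is of type $F_{k+1}$. In particular, a strongly irreducible lattice in a product of three or more compactly presented groups is finitely presented.
\end{corollary}

The range of dimensions is sharp, here and in Theorem~\ref{t:fill}. Indeed, Stuhler proved that ${\bf SL_2}(\mathcal O_S)$ is not of type $F_{|S|}$ over a global function field \cite{St}.

\subsection{Outline of proof}
The idea that we take from \cite{BEW} is the reduction to \emph{slices}. A complex whose dimension is less than the number of factors can be subdivided so that each cell omits a factor. The omitted factor leaves room to move the cell, and the motions of different cells can be joined up. In \cite{BEW} this takes place inside a parabolic subgroup, and the motion comes from Dirichlet's unit theorem. Here it takes place in all of $G$, and we move a cell by a random walk in the factor that it omits.

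For this to work, the walk in a single factor must bring any point of $G$ close to $\Gamma$ in linear time. That is Proposition~\ref{p:rec}. It is stated in Section~\ref{s:rec}, after notation in Section~\ref{s:pre} and an example in Section~\ref{s:ex}. Its proof is in the appendix, Section~\ref{s:app}, which depends only on Section~\ref{s:pre}.

Section~\ref{s:paths} treats paths, and Section~\ref{s:main} completes the proof of Theorem~\ref{t:main}. Section~\ref{s:fill} treats higher dimensions and proves Theorem~\ref{t:fill}.

\subsection{Acknowledgements}
Several other ideas are borrowed. Estimates like Proposition~\ref{p:rec} were proved for Lie groups by Eskin-Margulis \cite{EM}, using the algebraic structure. Choosing a filling at random so that it stays near a lattice is the strategy of Leuzinger-Young \cite{LY}. Lemma~\ref{l:kac} rests on Kac's argument for return times \cite{K}. In connection with Theorem~\ref{t:main}$(iii)$, we note that Bader-Gelander-Levit proved a spectral gap theorem for actions of products under different hypotheses \cite{BGL}. We do not use it.

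\section{Preliminaries}\label{s:pre}

\subsection{The metric}
For each $i$, fix a symmetric, open, relatively compact neighborhood $B_i$ of $1$ that generates $G_i$. Let $B=\prod_iB_i$. We take $|\cdot|$ to be word length with respect to $B$, so that $|g|=\max_i|g_i|$, and we let $d(g,h)=|g^{-1}h|$. We regard each $G_i$ as a subgroup of $G$. Integrals over $G$ are taken with respect to a left Haar measure.

\subsection{Depth}
An induction in Section~\ref{s:main} will require subgroups that are not discrete. So let $H\leq G$ be a closed subgroup of \emph{finite covolume}, meaning that
$$Z=H\backslash G$$
carries a Borel probability measure $\nu$ that is invariant under the right action of $G$.

The \emph{depth} of $g\in G$, or of $Hg\in Z$, is $\beta(g)=\beta(Hg)=d(g,H)$. Note that $\beta(zg)\leq\beta(z)+|g|$. For an integer $r\geq1$, the set
$$Z_r=\{\,z\in Z\mid\beta(z)\leq r\,\}$$
is the image of $B^r$. It is open and relatively compact. It has positive measure, since countably many of its translates cover $Z$.

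If $H$ is strongly irreducible, then every $G_i$-orbit in $Z$ is dense, because $HgG_i=HG_ig$.

We call $H$ \emph{undistorted} if, for some $R$, the set $H\cap B^R$ generates $H$ and the resulting word length is at most a constant times $|\cdot|$. Such an $H$ is compactly generated. For a lattice, $H\cap B^R$ is finite, and we recover the earlier definition.

\subsection{Random walks}
Fix a symmetric probability measure $\mu_i$ on $B_i$ whose density with respect to Haar measure is positive and bounded on $B_i$. A \emph{walk in $G_i$} is a sequence $w_t=s_1\cdots s_t$, for $t\in\NN=\{0,1,\ldots\}$, where the $s_u$ are independent with law $\mu_i$.

Given independent walks $w^1,\ldots,w^n$ in $G_1,\ldots,G_n$, and given ${\bf t}=(t_1,\ldots,t_n)\in\NN^n$, we write
$$w({\bf t})=(w^1_{t_1},\ldots,w^n_{t_n})\in G.$$

\subsection{Constants}
The letters $C$ and $a$ denote positive constants, large and small respectively, whose values may change between occurrences. Unless we say otherwise, they depend only on $G$, $H$, and the choices above.

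\section{An example to keep in mind}\label{s:ex}

This section is not used in the proofs. Let
$$G={\bf SL_2}\big(\FF_q((x^{-1}))\big)\times{\bf SL_2}\big(\FF_q((x))\big)$$
and let $\Gamma={\bf SL_2}(\FF_q[x,x^{-1}])$. Then $\Gamma$ is an irreducible lattice in $G$, and it acts on a product of two $(q+1)$-regular trees.

\subsection{One slice}
Freeze the second coordinate at the standard vertex. The resulting slice is a copy of the first tree. Its stabilizer ${\bf SL_2}(\FF_q[x])$ is not finitely generated, and the quotient of the slice is a ray \cite[Chapter II]{Se}. Depth is comparable to position along this ray. Thus, a path confined to one slice may be forced to go very deep.

\subsection{The other factor}
At a vertex far out along the ray, $q$ of the $q+1$ neighbors lie closer to the origin, so the random walk returns at linear speed. The same holds with the trees exchanged. Hence a path of length $R$ in the first direction that starts near the orbit of $\Gamma$ becomes shallow if its second coordinate walks for a time proportional to $R$.

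For the reducible lattice ${\bf SL_2}(\FF_q[x])\times{\bf SL_2}(\FF_q[x^{-1}])$ this fails, since moving in the second tree has no effect on depth in the first.

\section{Recurrence in a single factor}\label{s:rec}

The following proposition is all that we will need to know about the shape of $Z$.

\begin{proposition}\label{p:rec}
Let $H\leq G$ be closed, strongly irreducible, and of finite covolume.
\begin{quote}
$(i)$ There is an integer $\Theta\geq1$, and for every $b\geq0$ there are $C,a>0$, such that
$$\PP\big(\beta(z\,w({\bf t}))\geq s\big)\leq Ce^{-as}\quad\text{for all }s\geq0$$
whenever $z\in Z$ and ${\bf t}\in\NN^n$ satisfy either $\beta(z)\leq b$ or $\max_it_i\geq\Theta\beta(z)$.
\medskip

\noindent $(ii)$ There are $C,a>0$ with $\nu(\beta\geq s)\leq Ce^{-as}$ for all $s\geq0$.
\medskip

\noindent $(iii)$ The representation of $G$ on $L^2_0(Z)$ does not have almost invariant vectors.
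\end{quote}
\end{proposition}

The point of $(i)$ is that only one of the $n$ times has to be large. The proof is in Section~\ref{s:app}.

\section{Moving paths through slices}\label{s:paths}

In this section $H$ is as in Proposition~\ref{p:rec}. Our goal is

\begin{proposition}\label{p:undist}
The subgroup $H$ is undistorted.
\end{proposition}

\subsection{Factoring an element into short elements}

\begin{lemma}\label{l:factor}
There are $c>0$ and $C_0\geq1$ such that every $h\in H-\{1\}$ is a product $\gamma_1\cdots\gamma_N$ of elements of $H$ with
$$\sum_{j=1}^Ne^{c|\gamma_j|}\leq C_0|h|.$$
\end{lemma}

\begin{proof}
Let $R=|h|$ and $T=\Theta R$. Write $h=h'h''$ with $h'\in G_1$ and $h''\in G_2\times\cdots\times G_n$. Let $u$ and $v$ be independent walks in $G_1$ and $G_2$ respectively. We join $1$ to $h$ by concatenating the following six paths:
\begin{quote}
\begin{tabular}{ll}
$v_t$ & as $t$ goes from $0$ to $T$;\\
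$p\,v_T$ & as $p$ follows a geodesic from $1$ to $h'$ in $G_1$;\\
$h'u_tv_T$ & as $t$ goes from $0$ to $T$;\\
$h'u_Tv_t$ & as $t$ goes from $T$ to $0$;\\
$h'q\,u_T$ & as $q$ follows a geodesic from $1$ to $h''$ in $\prod_{i\geq2}G_i$;\\
$h\,u_t$ & as $t$ goes from $T$ to $0$.
\end{tabular}
\end{quote}
The result is a random sequence $1=x_0,x_1,\ldots,x_N=h$, where $N\leq4T+2R$ is not random. Distinct factors commute, so $d(x_{j-1},x_j)\leq1$.

Each $x_j$ has the form $g\,w({\bf t})$, where $g$ and $\bf t$ are not random and $\beta(g)\leq|g|\leq R$. On the first and last paths $g\in H$. On the other four, some entry of $\bf t$ equals $T$. Thus Proposition~\ref{p:rec}$(i)$, with $b=0$, applies to every $x_j$. Let $c=a/4$. Then $\EE\,e^{2c\beta(x_j)}\leq C$ for all $j$, so there is an outcome for which
$$\sum_{j=0}^Ne^{2c\beta(x_j)}\leq CR.$$

Fix this outcome. Let $h_j\in H$ be a point nearest to $x_j$, so that $h_0=1$ and $h_N=h$. Let $\gamma_j=h_{j-1}^{-1}h_j$. Then $|\gamma_j|\leq\beta(x_{j-1})+\beta(x_j)+1$, and therefore
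$$e^{c|\gamma_j|}\leq\tfrac12e^c\big(e^{2c\beta(x_{j-1})}+e^{2c\beta(x_j)}\big).$$
Summing over $j$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{p:undist}}
Choose an integer $R_0\geq 1$ such that $C_0R<e^{cR}$ for all $R>R_0$. Let $\|\cdot\|$ be word length with respect to $H\cap B^{R_0}$, with the value $\infty$ allowed. We show by induction on $|h|$ that
$$\|h\|\leq\min\big\{C_0|h|,\ e^{c|h|}\big\}\quad\text{for all }h\in H.$$

This is clear if $|h|\leq R_0$. Otherwise, factor $h$ as in Lemma~\ref{l:factor}. Since $e^{c|\gamma_j|}\leq C_0|h|<e^{c|h|}$, each $\gamma_j$ is shorter than $h$. By induction,
$$\|h\|\leq\sum_j\|\gamma_j\|\leq\sum_je^{c|\gamma_j|}\leq C_0|h|<e^{c|h|}.$$
This completes the proof. \qed

\section{Proof of the main result (Theorem~\ref{t:main})}\label{s:main}

Consider the following properties of a closed subgroup $H$ of finite covolume in a compactly generated group $G$. None of them depends on the choice of word metric.
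\begin{quote}
$(a)$ $H$ is undistorted.
\medskip

\noindent $(b)$ $\nu(\beta\geq s)$ decays exponentially in $s$.
\medskip

\noindent $(c)$ $L^2_0(H\backslash G)$ does not have almost invariant vectors.
\end{quote}
Propositions~\ref{p:rec} and~\ref{p:undist} give all three when $H$ is strongly irreducible, and so for every irreducible $H$ when $n=2$.

\subsection{From two factors to many}
We prove by induction on $n$ that $(a)$, $(b)$, and $(c)$ hold for every closed irreducible $H\leq G$ of finite covolume. Suppose $n\geq3$. Let $H'$ be the closure of the projection of $H$ to $G'=G_2\times\cdots\times G_n$, and let
$$L=G_1\times H'.$$
Since $H\leq L\leq G$, the spaces $H\backslash L$ and $L\backslash G=H'\backslash G'$ carry invariant probability measures $\nu_L$ and $\nu'$, and $\nu$ is the average of the translates $\nu_Lg$ with respect to $d\nu'(Lg)$. See \cite[Lemma 1.6]{Ra}.

The subgroup $H'$ is irreducible in $G'$. By induction the three properties hold for $H'\leq G'$, and hence for $L\leq G$. In particular $H'$ is compactly generated. Now $H$ is irreducible in the product $L$ of two compactly generated groups, so the three properties also hold for $H\leq L$. It remains to combine the two inclusions.

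Property $(a)$ is clearly transitive.

For $(b)$, let $\beta_L$ and $\beta'$ be the depth functions on $H\backslash L$ and $L\backslash G$. Represent a coset $Lg$ by an element with $|g|=\beta'(Lg)$. Then $\beta(yg)\leq C\beta_L(y)+\beta'(Lg)$ for all $y\in H\backslash L$. Thus
$$\nu(\beta\geq s)\leq\nu_L\big(\beta_L\geq s/(2C)\big)+\nu'(\beta'\geq s/2).$$

For $(c)$, we use the following fact from \cite[III.1.11]{Ma}. Suppose $L\leq G$ is closed, has finite covolume, and satisfies $(c)$. If a unitary representation of $L$ does not have almost invariant vectors, then neither does the representation of $G$ induced from it. Property $(c)$ for $H\leq G$ now follows from the decomposition
$$L^2_0(H\backslash G)\cong L^2_0(L\backslash G)\oplus\mathrm{Ind}_L^G\,L^2_0(H\backslash L).$$

\subsection{Conclusion}
Take $H=\Gamma$. Properties $(a)$ and $(c)$ are parts $(i)$ and $(iii)$ of the theorem.

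For part $(ii)$, enumerate $\Gamma$ and start with any Borel fundamental domain. Replace each of its points $x$ with $\gamma x$, where $\gamma$ is the first element of $\Gamma$ that minimizes $|\gamma x|$. This yields a Borel fundamental domain $\mathcal D$ on which $|x|=\beta(x)$. If $x\in\mathcal D$ and $xg=\alpha(x,g)x'$ with $x'\in\mathcal D$, then $|x'|=\beta(xg)\leq\beta(x)+|g|$. So by $(a)$,
$$\|\alpha(x,g)\|\leq C|\alpha(x,g)|\leq2C\big(\beta(x)+|g|\big).$$
Haar measure on $\mathcal D$ is a multiple of $\nu$, so part $(ii)$ follows from $(b)$. \qed

\section{Moving manifolds through slices}\label{s:fill}

In this section $H=\Gamma$ is a strongly irreducible lattice, and we prove Theorem~\ref{t:fill}.

Let $X_i\subseteq G_i$ be a maximal set whose points are at mutual distance at least $3$, and let $X=\prod_iX_i$. The sets $xB$ with $x\in X$ are disjoint, so the number of points of $X$ in a ball is bounded in terms of its radius. Choose retractions $G_i\to X_i$ that move points by at most $2$, and let $\pi:G\to X$ be their product.

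For $Y\subseteq X$, let $\mathrm{Box}(Y)\subseteq X$ be the product of the $n$ projections of $Y$. If $Y$ has diameter at most $r$, then so does $\mathrm{Box}(Y)$. We write $\#M$ for the number of simplices in a complex $M$. If $f$ is defined on the vertices of $M$, then $f(\sigma)$ denotes the image of the vertex set of a simplex $\sigma$.

The theorem will follow from repeated use of

\begin{proposition}\label{p:push}
Given $r\geq5$ and $b\geq0$, there is a constant $C_1$ with the following property. Let $M$ be a finite simplicial complex of dimension less than $n$, let $R\geq2$, and let $f:M^{(0)}\to X$ have scale $r$ with $\beta\circ f\leq R$. Then there is a subdivision $M'$ of $M$ and a map $f':M'^{(0)}\to X$ of scale $r$ such that
\begin{quote}
$(i)$ $\#M'\leq R^{C_1}\#M$;
\medskip

\noindent $(ii)$ $\beta\circ f'\leq C_1\log R$; and
\medskip

\noindent $(iii)$ if $\sigma$ is a simplex of $M$ with $\beta\leq b$ on $f(\sigma)$, then $f'$ sends every vertex of $M'$ that lies in $\sigma$ into $\mathrm{Box}(f(\sigma))$.
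\end{quote}
\end{proposition}

It is important that the scale does not increase.

\subsection{Subdividing into slices}
The next lemma is a version of the subdivision into slices from \cite{BEW}. It also leaves room between the slices in which to run the walks.

\begin{lemma}\label{l:slice}
Let $M$ be a finite simplicial complex of dimension less than $n$, and let $T\geq1$ be an integer. There is a subdivision $M'$ with $\#M'\leq(2T)^C\#M$, where $C$ depends only on $n$, and there are functions
$$v_i:M'^{(0)}\to M^{(0)},\qquad t_i:M'^{(0)}\to\{0,\ldots,T\}\qquad(1\leq i\leq n)$$
such that
\begin{quote}
$(i)$ $v_i(p)$ is a vertex of the smallest simplex of $M$ that contains $p$;
\medskip

\noindent $(ii)$ $\max_it_i(p)=T$ for every $p$; and
\medskip

\noindent $(iii)$ if $p$ and $q$ are adjacent, then for each $i$, either $v_i(p)=v_i(q)$ and $|t_i(p)-t_i(q)|\leq1$, or else $t_i(p)=t_i(q)=0$.
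\end{quote}
\end{lemma}

\begin{proof}
List the vertices of $M$ as $e_1,\ldots,e_N$. For a point $p\in M$, let $c_j(p)$ be the sum of its first $j$ barycentric coordinates, so that
$$0=c_0(p)\leq c_1(p)\leq\cdots\leq c_N(p)=1.$$
Let $\theta_i=i/(n+1)$ and $\eta=1/(2n+2)$. Define $v_i(p)$ to be the vertex $e_j$ for which $c_{j-1}(p)<\theta_i\leq c_j(p)$. Then $(i)$ holds. Also define
$$\delta_i(p)=\min_j|c_j(p)-\theta_i|,\qquad t_i(p)=\min\big\{T,\lfloor T\delta_i(p)/\eta\rfloor\big\}.$$

Because $\dim M<n$, the numbers $c_j(p)$ take at most $n-1$ distinct values in $(0,1)$. The $n$ intervals $(\theta_i-\eta,\theta_i+\eta)$ are disjoint and lie in $(0,1)$, so one of them contains no $c_j(p)$. For that $i$ we have $t_i(p)=T$, which is $(ii)$.

Each $c_j$ is affine on the simplices of $M$. A barycentric subdivision multiplies the largest oscillation of such a function on a simplex by at most $(n-1)/n$, and it multiplies the number of simplices by at most a constant depending on $n$. So after at most $C\log(2T)$ barycentric subdivisions we reach a complex $M'$, of the required size, on whose simplices every $c_j$ varies by less than $\eta/T$.

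Let $p$ and $q$ be adjacent in $M'$. Then $|\delta_i(p)-\delta_i(q)|<\eta/T$, so $|t_i(p)-t_i(q)|\leq1$. If $v_i(p)\neq v_i(q)$, then $\theta_i$ lies between $c_j(p)$ and $c_j(q)$ for some $j$. In that case $\delta_i(p)$ and $\delta_i(q)$ are both less than $\eta/T$, and $t_i(p)=t_i(q)=0$. This is $(iii)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:push}}
Constants in this proof may depend on $r$ and $b$. Apply Lemma~\ref{l:slice} with $T=\lceil\Theta(R+r)\rceil$. As $R\geq2$, part $(i)$ holds once $C_1$ is large.

For each $x$ in the image of $f$ with $\beta(x)>b$, and for each $i$, let $w^{x,i}$ be a walk in $G_i$. We take all of these walks to be independent. If $\beta(x)\leq b$, then we set $w^{x,i}_t=1$ for all $t$.

Let $\mathcal T$ be the finite set of $n$-tuples ${\bf x}=(x^1,\ldots,x^n)$ of points in the image of $f$ whose mutual distances are at most $r$. For ${\bf x}\in\mathcal T$ and ${\bf t}\in\NN^n$, let
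$$g({\bf x},{\bf t})=\big(x^1_1\,w^{x^1,1}_{t_1},\ \ldots,\ x^n_n\,w^{x^n,n}_{t_n}\big)\in G,$$
where $x^i_i$ is the $i$-th coordinate of $x^i$. For a vertex $p$ of $M'$, the tuple ${\bf x}(p)=\big(f(v_i(p))\big)_i$ is in $\mathcal T$ by Lemma~\ref{l:slice}$(i)$. We write ${\bf t}(p)=(t_i(p))_i$ and define
$$f'(p)=\pi\big(g({\bf x}(p),{\bf t}(p))\big).$$

Let $p$ and $q$ be adjacent, and compare the $i$-th coordinates of $f'(p)$ and $f'(q)$. In the first case of Lemma~\ref{l:slice}$(iii)$, they are retractions of points at distance at most $1$, so they are within $5\leq r$ of each other. In the second case, they are the $i$-th coordinates of the images under $f$ of two vertices of one simplex of $M$. Thus $f'$ has scale $r$ for every outcome of the walks. Part $(iii)$ also holds for every outcome, since the walks involved are constant.

It remains to choose an outcome for which $(ii)$ holds. Given $s\geq0$ and ${\bf x}\in\mathcal T$, let $E_{\bf x}$ be the event that $\beta(g({\bf x},{\bf t}))\geq s$ for some ${\bf t}\in\NN^n$ with $\max_it_i=T$.

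The point $z=(x^1_1,\ldots,x^n_n)$ is within $r$ of every $x^i$. If some $x^i$ has depth at most $b$, then $\beta(z)\leq b+r$, and $g({\bf x},{\bf t})$ has the law of $z\,w({\bf t}')$, where ${\bf t}'$ is obtained from $\bf t$ by setting some entries to $0$. Otherwise $g({\bf x},{\bf t})$ has the law of $z\,w({\bf t})$, and $\max_it_i=T\geq\Theta\beta(z)$. In both cases Proposition~\ref{p:rec}$(i)$ applies, so
$$\PP(E_{\bf x})\leq C(T+1)^ne^{-as}.$$

The event $E_{\bf x}$ is independent of the family of all $E_{\bf y}$ for which $\bf y$ and $\bf x$ have no point in common. Balls of a given radius in $X$ have bounded cardinality, so the number of remaining tuples $\bf y$ is at most a constant $D$ that does not depend on $M$, $f$, or $R$.

Recall the Lov\'asz local lemma \cite[Chapter 5]{AS}. Suppose that each of finitely many events has probability at most $1/(e(D+1))$ and is independent of the family of all but at most $D$ of the others. Then with positive probability none of them occurs. In our case the hypothesis holds for some $s\leq C\log R$. For an outcome that avoids every $E_{\bf x}$, Lemma~\ref{l:slice}$(ii)$ gives $\beta\circ f'\leq s+2$. This proves $(ii)$. \qed

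\subsection{Proof of Theorem~\ref{t:fill}}
Let $M$ be the domain of $\Sigma$, and let $N=\mathrm{vol}(\Sigma)$. Components of $M$ without boundary can be sent to $1\in\Gamma$, so we assume there are none. If $k=1$, then $M$ is a union of arcs, and the linear bound follows from Proposition~\ref{p:undist}.

In general, let $r=r_1+5$ and $b=r+2$. The map $f_0=\pi\circ\Sigma$ has scale $r$. Its depth is at most $2$ on $\partial M$, and hence at most $R=rN+2$ everywhere. For a simplex $\sigma$ of $\partial M$, the depth is at most $b$ on $\mathrm{Box}(f_0(\sigma))$.

Choose $R_1\geq2$ such that $C_1\log y\leq\sqrt y$ for all $y\geq R_1$. Apply Proposition~\ref{p:push} successively with the depth bounds $R,R^{1/2},R^{1/4},\ldots$, stopping once the bound is at most $R_1$. We obtain a subdivision $M^*$ of $M$ and a map $f^*$ of scale $r$ and depth at most $R_1$, with
$$\#M^*\leq R^{2C_1}\#M\leq(rN+2)^{2C_1}N^n.$$
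The box of a subset of a box is contained in that box. So by Proposition~\ref{p:push}$(iii)$ and induction, every vertex of $M^*$ that lies in a simplex $\sigma$ of $\partial M$ is sent into $\mathrm{Box}(f_0(\sigma))$.

Now move each value of $f^*$ to a nearest point of $\Gamma$. To restore the boundary, attach a collar $\partial M\times[0,1]$ to $M^*$ along $\partial M\times\{0\}$. This does not change the topological type. Give $\partial M\times\{1\}$ the original triangulation, and map it by $\partial\Sigma$. Triangulate the prisms $\sigma\times[0,1]$, in order of increasing dimension, by coning the boundary of each from one new vertex, and send that vertex to a point of $\Sigma(\sigma)$.

All vertices of $\sigma\times[0,1]$ are sent to within $r+2+R_1$ of any given point of $\Sigma(\sigma)$. We have therefore built a coarse manifold in $\Gamma$ of scale $r_2=2(r+2+R_1)$, with boundary $\partial\Sigma$, and with volume at most $\#M^*+2N^n$. \qed

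\section{Appendix: Return times and a proof of Proposition~\ref{p:rec}}\label{s:app}

Throughout this section, $H$ is closed, strongly irreducible, and of finite covolume.

\subsection{Returning within one factor}
We first show that any single factor contains a short route back to $Z_1$.

\begin{lemma}\label{l:steer}
There is an integer $\kappa\geq1$ such that for every $z\in Z$ and every $i$, there is some $g\in G_i$ with $|g|\leq\kappa\beta(z)$ and $zg\in Z_1$.
\end{lemma}

\begin{proof}
The $G_i$-orbits are dense, so the open sets $Z_1g^{-1}$ with $g\in G_i$ cover $Z$. Since $Z_2$ is relatively compact, there is an integer $m$ such that for each $i$, every point of $Z_2$ is carried into $Z_1$ by an element of $G_i$ of length at most $m$.

Let $r=\beta(z)$. Write $z=Hs_1\cdots s_rg_0$, where $g_0\in G_i$ has length at most $r$, and where each $s_l\in B$ has trivial $i$-th coordinate. Because $Z_1B\subseteq Z_2$, we can choose $g_1,\ldots,g_r\in G_i$ in turn, each of length at most $m$, so that
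$$Hs_1g_1\cdots s_lg_l\in Z_1\quad\text{for all }l\leq r.$$
The $s_l$ commute with $G_i$, so $g=g_0^{-1}g_1\cdots g_r$ carries $z$ into $Z_1$. We let $\kappa=m+1$.
\end{proof}

\subsection{A weak bound on return times}
The next lemma lets us pass from averages over $Z$ to individual starting points.

\begin{lemma}\label{l:density}
If $z\in Z_2$ and $f\geq0$ is a Borel function on $Z$, then $\int_Bf(zg)\,dg\leq C\int_Zf\,d\nu$.
\end{lemma}

\begin{proof}
For any $y\in Z_1$ we have $z\in yB^3$, and so $\int_Bf(zg)\,dg\leq\int_{B^4}f(yg)\,dg$. Integrate over $y\in Z_1$ and use the invariance of $\nu$. This gives the lemma with $C=\mathrm{vol}(B^4)/\nu(Z_1)$.
\end{proof}

Fix $i$, and let $w$ be a walk in $G_i$. Define
$$\tau(z)=\inf\{\,t\geq0\mid zw_t\in Z_1\,\},\qquad\varepsilon(t)=\sup_{z\in Z_2}\PP(\tau(z)>t).$$
Finite covolume enters through

\begin{lemma}\label{l:kac}
$t\,\varepsilon(t)\to0$ as $t\to\infty$.
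\end{lemma}

\begin{proof}
Choose a symmetric open neighborhood $V=\prod_jV_j$ of $1\in G$ with $V^2\subseteq B$. Let $O\subseteq Z$ be the image of $V$, and let
$$q_t(y)=\PP(yw_u\notin O\text{ for all }0\leq u\leq t).$$
Let $z\in Z_2$ and $v\in\prod_{j\neq i}V_j$. As $v$ commutes with the walk, $zvw_u\in O$ implies $zw_u\in Z_1$. Conditioning on the first step therefore gives
$$\PP(\tau(z)>t+1)\leq\int q_t(zvs)\,d\mu_i(s).$$
Average this over $v$ with respect to Haar measure. The law of $vs$ has bounded density on $B$, and $zB\subseteq Z_3$. So Lemma~\ref{l:density} yields
\begin{equation}\label{e:avg}
\varepsilon(t+1)\leq C\int_{Z_3}q_t\,d\nu.
\end{equation}

Let $Y_0\in Z$ have law $\nu$, and let $w'$ be a second walk in $G_i$, with $Y_0$, $w$, and $w'$ independent. Set $Y_u=Y_0w_u$ and $Y_{-u}=Y_0w'_u$ for $u\geq0$. Because $\nu$ is invariant and $\mu_i$ is symmetric, $(Y_u)_{u\in\mathbb Z}$ is a stationary process. Let
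$$p(t)=\PP(Y_0\in O\text{ and }Y_u\notin O\text{ for all }1\leq u\leq t).$$
By stationarity, $p(t)$ is the probability that the last visit to $O$ at or before time $0$ occurs at time $-t$. Hence $\sum_tp(t)\leq1$. Since $p$ is nonincreasing, $t\,p(t)\to0$.

For each $y\in Z$, the set of $g\in G_i$ with $yg\in O$ is open and nonempty, so $\PP(yw_u\in O)>0$ for some $u$. This probability is lower semicontinuous in $y$ by Fatou's lemma. As $Z_3$ is relatively compact, there are $\ell\geq1$ and $\delta>0$ such that the walk from any point of $Z_3$ visits $O$ by time $\ell$ with probability at least $\delta$. Apply this to $w'$. The past and the future are independent given $Y_0$, so
\begin{align*}
\delta\int_{Z_3}q_t\,d\nu&\leq\PP\big(Y\text{ visits }O\text{ during }[-\ell,0]\text{ but not during }[0,t]\big)\\
&\leq\sum_{u=1}^{\ell}p(t+u)\leq\ell\,p(t).
\end{align*}
Together with (\ref{e:avg}), this proves the lemma.
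\end{proof}

\subsection{An exponential bound on return times}
The weak bound improves itself. Suppose that a walk from $Z_2$ has not reached $Z_1$ by time $t$. Its position is then joined to $Z_1$ by a path of length $O(t)$ in a \emph{different} factor. The walk carries this path along rigidly, and we can wait for its vertices to enter $Z_1$ one after another. So a failure, which has probability $o(1/t)$, costs $O(t)$ new attempts. This is a subcritical branching process, and the next proof estimates its generating function.

\begin{lemma}\label{l:exp}
There are $\lambda>0$ and $C$ such that $\EE\,e^{\lambda\tau(z)}\leq e^{C\beta(z)}$ for every $z\in Z$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:kac} we can fix an integer $t\geq1$ such that $k\,\varepsilon(t)<1$, where $k=\kappa(t+2)$. The function
$$\psi(x)=1+\varepsilon(t)(x^k-1)$$
has $\psi(1)=1$ and $\psi'(1)<1$. So we can fix $\xi>1$, and then $\lambda>0$, such that $e^{\lambda t}\psi(\xi)\leq\xi$. For $m\in\NN$, let
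$$\phi(m)=\sup_{z\in Z_2}\EE\,e^{\lambda\min\{\tau(z),m\}}.$$

We claim that
\begin{equation}\label{e:chain}
\EE\,e^{\lambda\min\{\tau(z),m\}}\leq\phi(m)^{\kappa\beta(z)}\quad\text{for all }z\in Z.
\end{equation}
Choose $j\neq i$. By Lemma~\ref{l:steer}, applied to $G_j$, we can write $z=z_0s_1\cdots s_N$ with $z_0\in Z_1$, with $s_l\in B_j$, and with $N\leq\kappa\beta(z)$. Let $z_l=z_0s_1\cdots s_l$. Let $\sigma_0=0$, and let $\sigma_l$ be the first time $u\geq\sigma_{l-1}$ at which $z_lw_u\in Z_1$. Since $s_l$ commutes with the walk,
$$z_lw_{\sigma_{l-1}}=z_{l-1}w_{\sigma_{l-1}}s_l\in Z_1B\subseteq Z_2.$$
By the strong Markov property and Lemma~\ref{l:kac}, each $\sigma_l$ is almost surely finite. Moreover, the conditional expectation of $e^{\lambda\min\{\sigma_l-\sigma_{l-1},m\}}$, given the walk up to time $\sigma_{l-1}$, is at most $\phi(m)$. Now $\tau(z)\leq\sigma_N$, so
$$\min\{\tau(z),m\}\leq\sum_{l=1}^N\min\{\sigma_l-\sigma_{l-1},m\},$$
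and (\ref{e:chain}) follows.

Next let $z\in Z_2$ and $m\geq1$. The event $\tau(z)>t$ has probability at most $\varepsilon(t)$. On this event $\tau(z)=t+\tau'$, where $\tau'$ is the time that the rest of the walk takes to bring $zw_t$ into $Z_1$. In that case $\min\{\tau(z),m\}\leq t+\min\{\tau',m-1\}$. Since $\beta(zw_t)\leq t+2$, the Markov property and (\ref{e:chain}) give
$$\phi(m)\leq e^{\lambda t}\Big(1+\varepsilon(t)\big(\phi(m-1)^k-1\big)\Big)=e^{\lambda t}\psi(\phi(m-1)).$$

We have $\phi(0)=1$, and $\psi$ is nondecreasing on $[1,\infty)$. By induction, $\phi(m)\leq\xi$ for all $m$. Letting $m\to\infty$ in (\ref{e:chain}) proves the lemma with $C=\kappa\log\xi$.
\end{proof}

From return times we pass to the depth at a fixed time.

\begin{lemma}\label{l:fixed}
There are $C_2,a_2>0$ such that for all $z\in Z$, $t\in\NN$, and $s\geq0$,
$$\PP(\beta(zw_t)\geq s)\leq C_2e^{-a_2s}\big(1+e^{C_2\beta(z)-a_2t}\big).$$
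\end{lemma}

\begin{proof}
We may assume that $s\geq2$. We split the event $\beta(zw_t)\geq s$ according to whether $\tau(z)>t$.

The event is empty unless $t\geq s-\beta(z)$, in which case $t\geq(t+s-\beta(z))/2$. So by Lemma~\ref{l:exp}, the part with $\tau(z)>t$ has probability at most
$$e^{C\beta(z)-\lambda(t+s-\beta(z))/2}.$$

On the part with $\tau(z)\leq t$, let $t-m$ be the last time, up to $t$, at which the walk from $z$ is in $Z_1$. Then $m\geq s-1$. One step later the walk is in $Z_2$, and it stays out of $Z_1$ from then through time $t$. So this part has probability at most $\sum_{m\geq s-1}\varepsilon(m-1)$. By Lemma~\ref{l:exp}, that is at most $Ce^{-\lambda s}$.

The lemma follows with $a_2=\lambda/2$.
\end{proof}

There are finitely many factors, so we can take $C_2$ and $a_2$ to be independent of $i$.

\subsection{Proof of Proposition~\ref{p:rec}}
For part $(i)$, let $\Theta=\lceil C_2/a_2\rceil$. Suppose that $Y$ is a random point of $Z$ that is independent of a walk $w$ in some factor. By Lemma~\ref{l:fixed},
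$$\PP(\beta(Yw_t)\geq s)\leq\PP\big(\beta(Y)\geq a_2s/(2C_2)\big)+2C_2e^{-a_2s/2}.$$
Thus an exponential tail bound for $\beta(Y)$ gives one for $\beta(Yw_t)$, with constants that do not depend on $t$.

The $n$ walks that make up $w({\bf t})$ are independent and commute, so we may apply them to $z$ in any order. If $\beta(z)\leq b$, then we start with $Y=z$ and use the observation above $n$ times. If $t_i\geq\Theta\beta(z)$, then we start with $Y=zw^i_{t_i}$. Lemma~\ref{l:fixed} gives $\PP(\beta(Y)\geq s)\leq2C_2e^{-a_2s}$, and we use the observation $n-1$ times.

\medskip

For part $(ii)$, let $w$ be a walk in $G_1$. The invariance of $\nu$ gives
$$\nu(\beta\geq s)=\int_Z\PP(\beta(zw_t)\geq s)\,d\nu(z)$$
for every $t$. The integrand is at most $1$, and by Lemma~\ref{l:fixed} its upper limit as $t\to\infty$ is at most $C_2e^{-a_2s}$. Now apply Fatou's lemma.

\medskip

For part $(iii)$, take $i=1$ and let $Pf(z)=\int f(zs)\,d\mu_1(s)$. The function $W(z)=\EE\,e^{\lambda\tau(z)}$ is finite by Lemma~\ref{l:exp}, and conditioning on the first step shows that $PW=e^{-\lambda}W$ outside $Z_1$. Let $f\in L^2(Z)$ vanish on $Z_1$, and integrate the inequality
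$$2|f(z)f(zs)|\leq|f(z)|^2\frac{W(zs)}{W(z)}+|f(zs)|^2\frac{W(z)}{W(zs)}$$
against $\nu\times\mu_1$. The two terms on the right have the same integral, because $\mu_1$ is symmetric. We obtain
\begin{equation}\label{e:schur}
|\langle Pf,f\rangle|\leq e^{-\lambda}\|f\|_2^2.
\end{equation}

Suppose that $f_m\in L^2_0(Z)$ is an almost invariant sequence of unit vectors. Any weak limit point is invariant and has mean zero, so $f_m\to0$ weakly. Let $Qf(z)$ be the average of $f(zg)$ over $g\in B$. By Lemma~\ref{l:density}, the maps $f\mapsto Qf(z)$ for $z\in Z_1$ are uniformly bounded linear functionals on $L^2(Z)$. Hence $Qf_m\to0$ pointwise and boundedly on $Z_1$.

Since $\|Qf_m-f_m\|_2\to0$, the restrictions of the $f_m$ to $Z_1$ tend to $0$ in $L^2$. Applying (\ref{e:schur}) to their restrictions to $Z-Z_1$ then gives $\limsup_m|\langle Pf_m,f_m\rangle|\leq e^{-\lambda}$. But almost invariance implies $\langle Pf_m,f_m\rangle\to1$. This contradiction proves $(iii)$. \qed

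\begin{thebibliography}{BEW}

\bibitem[AS]{AS} N. Alon and J. Spencer, \emph{The probabilistic method}, Wiley, 1992.

\bibitem[BGL]{BGL} U. Bader, T. Gelander, and A. Levit, \emph{Spectral gap for products and a strong normal subgroup theorem}, preprint, 2024.

\bibitem[BS]{BS} U. Bader and Y. Shalom, \emph{Factor and normal subgroup theorems for lattices in products of groups}, Invent. Math. 163 (2006), 415--454.

\bibitem[BaL]{BaL} H. Bass and A. Lubotzky, \emph{Tree lattices}, Birkh\"auser, 2001.

\bibitem[BeL]{BeL} B. Bekka and A. Lubotzky, \emph{Lattices with and lattices without spectral gap}, Groups Geom. Dyn. 5 (2011), 251--264.

\bibitem[BEW]{BEW} M. Bestvina, A. Eskin, and K. Wortman, \emph{Filling boundaries of coarse manifolds in semisimple and solvable arithmetic groups}, J. Eur. Math. Soc. 15 (2013), 2165--2195.

\bibitem[Br]{Br} K. S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987), 45--75.

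\bibitem[CM]{CM} P.-E. Caprace and N. Monod, \emph{Future directions in locally compact groups: a tentative problem list}, in: New directions in locally compact groups, Cambridge Univ. Press, 2018.

\bibitem[CR]{CR} P.-E. Caprace and B. R\'emy, \emph{Non-distortion of twin building lattices}, Geom. Dedicata 147 (2010), 397--408.

\bibitem[CH]{CH} Y. Cornulier and P. de la Harpe, \emph{Metric geometry of locally compact groups}, European Math. Soc., 2016.

\bibitem[EM]{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in: Random walks and geometry, de Gruyter, 2004, 431--444.

\bibitem[GKM]{GKM} T. Gelander, A. Karlsson, and G. Margulis, \emph{Superrigidity, generalized harmonic maps and uniformly convex spaces}, Geom. Funct. Anal. 17 (2008), 1524--1550.

\bibitem[K]{K} M. Kac, \emph{On the notion of recurrence in discrete stochastic processes}, Bull. Amer. Math. Soc. 53 (1947), 1002--1010.

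\bibitem[LY]{LY} E. Leuzinger and R. Young, \emph{Filling functions of arithmetic groups}, Ann. of Math. 193 (2021), 733--792.

\bibitem[LMR]{LMR} A. Lubotzky, S. Mozes, and M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES 91 (2000), 5--53.

\bibitem[Ma]{Ma} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mo]{Mo} N. Monod, \emph{Superrigidity for irreducible lattices and geometric splitting}, J. Amer. Math. Soc. 19 (2006), 781--814.

\bibitem[Ra]{Ra} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[Re]{Re} B. R\'emy, \emph{Integrability of induction cocycles for Kac-Moody groups}, Math. Ann. 333 (2005), 29--43.

\bibitem[Se]{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[Sh]{Sh} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000), 1--54.

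\bibitem[St]{St} U. Stuhler, \emph{Homological properties of certain arithmetic groups in the function field case}, Invent. Math. 57 (1980), 263--281.

\end{thebibliography}

\end{document}
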